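\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tr}{\mathsf{T}}
\DeclareMathOperator{\rank}{rank}

\title{Linear Matroid Parity in Streams via Load Balancing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of linear matroid parity consists of pairs of vectors, and the task is to choose as many pairs as possible so that all chosen vectors are linearly independent. The problem contains both matching in general graphs and linear matroid intersection. For these two special cases, a semi-streaming $(1-\eps)$-approximation is known to need only a constant number of passes.

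\smallskip
We prove the same for linear matroid parity. Over any field, our algorithm finds a $(1-\eps)$-approximation in $O(1/\eps^2)$ passes while storing $O(\nu/\eps^2)$ pairs, where $\nu$ is the optimum. To our knowledge, no bound depending on $\eps$ alone was known before, even for graphic matroids. Our bound equals the best such bound for bipartite matching.

\smallskip
The algorithm repeatedly runs the greedy algorithm on every level of a hierarchy of matrices. The hierarchy resembles the nested $b$-matchings that Assadi, Bernstein, and Langley used for all-norm load balancing.
\end{abstract}

\section{Introduction}

An instance of \emph{linear matroid parity} is a family $E$ of $m$ \emph{lines}. A line is a two-dimensional subspace of $\F^r$, given by two vectors that span it. A set of $t$ lines is a \emph{matching} if its span has dimension $2t$, and we seek a matching of the largest possible size $\nu=\nu(E)$. Taking a line $\langle e_u,e_v\rangle$ for each edge $uv$ of a graph gives maximum matching. Lines $\langle(b,0),(0,b')\rangle$ give linear matroid intersection. Lines spanned by two vectors of the form $e_u-e_v$ give \emph{graphic matroid parity}, which includes finding a largest forest in a $3$-uniform hypergraph.

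Lov\'asz~\cite{Lov80} proved a min-max theorem for the problem and solved it in polynomial time. Further exact algorithms appear in~\cite{GS86,CLL14,HI26}, and in~\cite{Ter26b} for the graphic case. For matroids given by an independence oracle, the problem takes exponential time~\cite{JK82}, although local search gives an approximation scheme~\cite{LSV13}.

We consider the problem in the semi-streaming model~\cite{FKMSZ05}. The lines are presented in an arbitrary order, and an algorithm may read this sequence a few times, but it has room for little more than a solution. For graphic matroid parity on $n$ vertices, this means $n\cdot\mathrm{polylog}(n)$ bits for fixed $\eps$, while the input can have $\Theta(n^4)$ lines.

A central question in this model is which problems admit a $(1-\eps)$-approximation in a number of passes that depends only on $\eps$. For bipartite matching, the best bound is $O(\eps^{-2})$, due to Assadi, Liu, and Tarjan~\cite{ALT21}. For general graphs, McGregor's exponential bound~\cite{McG05} was lowered to $O(\eps^{-19})$~\cite{FMU22}, then to $O(\eps^{-6})$~\cite{MMSS25}, and very recently to $O(\eps^{-2})$ by Terao~\cite{Ter26a} and by Chen~\cite{Che26}. Matroid intersection has a constant-pass auction algorithm~\cite{HK26} (see also~\cite{BT25}). Another group of algorithms obtains a better dependence on $\eps$ in return for a logarithmic dependence on the input size~\cite{Ass24,Qua24}.

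These results do not cover linear matroid parity. A maximal matching gives a $1/2$-approximation in one pass, and we know of no constant-pass approximation scheme, even in the graphic case. The difficulty is that the problem has the odd sets of general matching, but no vertices on which to place prices or grow alternating trees.

\subsection{Our results}

We show that the general problem needs no more passes than the best bound known for bipartite matching.

\begin{theorem}[Formalized in Theorem~\ref{thm:main}]\label{thm:intro}
Over every field, linear matroid parity has a deterministic $(1-\eps)$-approximation algorithm that makes $O(\eps^{-2})$ passes and stores $O(\nu/\eps^2)$ lines. If the field is finite and the input vectors have $O(1)$ nonzero entries each, its total memory is $O(\nu/\eps^4)$ words.
\end{theorem}

In particular, graphic matroid parity and maximum forests in $3$-uniform hypergraphs have $O(\eps^{-2})$-pass semi-streaming algorithms. Over finite fields, a randomized version runs in polynomial time within the same bounds. The deterministic version takes exponential time. We treat only the unweighted problem.

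The theorem is of most interest when lines have short descriptions. With room for $r^2$ field elements, one could store the matrix of Theorem~\ref{thm:lovasz} at a random point and read off $\nu$. We do not claim that $\eps^{-2}$ is optimal: the known lower bound is $\Omega(\log(1/\eps))$ passes~\cite{LNNS26}. Any improvement, however, would also be an improvement for bipartite matching.

Some assumption on the matroid is necessary. Following~\cite{JK82}, take $m$ disjoint pairs in a matroid of rank four whose only dependent sets of size at most four are the unions of two pairs. Declaring any one such union independent gives another matroid, and raises the optimum from one to two. Suppose a deterministic algorithm stores $M$ pairs and can test independence only among these and the arriving pair. It sees at most $mM$ of the unions in a pass, so it needs $(m-1)/(2M)$ passes to beat the ratio $1/2$.

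\subsection{Our techniques}

We take the idea of boosting from the all-norm load balancing algorithm of Assadi, Bernstein, and Langley~\cite{ABL23}. They boost a weak one-pass oracle, which achieves only a constant fraction of what is possible. The oracle computes greedy $b$-matchings for a whole hierarchy of capacities at once, and the sizes of the levels control every $\ell_p$-norm of the server loads.

Our oracle has a similar structure, in vector spaces. A capacity becomes a bound on the degree of a vector of polynomials, and the size of a $b$-matching becomes the rank of a matrix. The hierarchy of ranks again determines a load vector, and one greedy pass on every level either improves the balance of this vector or proves that the stored lines are nearly optimal. The two boosting methods differ. The boosting in~\cite{ABL23} keeps a multiplicative weight for each client, and we have no clients. Instead we keep every line the oracle returns, and the kernels of our matrices decide which lines matter in the next pass.

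Several other ingredients have precedents. Our matrices are restricted forms of the \emph{blow-ups} used for non-commutative rank~\cite{IQS17,DM17}. Polynomial versions of blow-ups were applied to bipartite matching in~\cite{CGGRT26}. Unrestricted blow-ups compute only the fractional relaxation of matroid parity~\cite{OS23}, so the restriction is essential. Increasing a rank greedily goes back to Geelen~\cite{Gee00} and Geelen and Iwata~\cite{GI05}. Counting the roots of a determinant, as in Lemma~\ref{lem:degree}, is familiar from~\cite{GK16}. The upper bound on $\nu$ that we extract has the form of the dual in Lov\'asz's theorem~\cite{Lov80}.

\section{Preliminaries}

We write $V=\F^r$ and $a\cdot\xi=\sum_i a_i\xi_i$. Orthogonality refers to this product unless we say otherwise. For $H\subseteq E$, the size of a largest matching in $H$ is $\nu(H)$. We write $t^+=\max\{t,0\}$. The degree of a vector of polynomials is the largest degree of an entry, with $\deg 0=-\infty$.

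\paragraph*{Lines and matrices.}
A line $\ell=\langle b,b'\rangle$ defines the matrix $B_\ell=bb'^{\tr}-b'b^{\tr}$. It is \emph{alternating}, meaning skew-symmetric with zero diagonal. Over any field, an alternating matrix has even rank, and its columns are orthogonal to its kernel.

\begin{theorem}[\cite{Lov79}]\label{thm:lovasz}
If the $x_\ell$ are distinct variables, then $\sum_{\ell\in H}x_\ell B_\ell$ has rank $2\nu(H)$.
\end{theorem}

\begin{observation}\label{obs:first}
Let $A,B$ be matrices with $A\xi=0$, $\eta^{\tr}A=0$ and $\eta^{\tr}B\xi\ne0$. If $x$ is a new variable, then $\rank(A+xB)>\rank A$.
\end{observation}
\begin{proof}
Choose bases containing $\xi$ and $\eta$ in which $A$ is an identity block padded with zeros. The minor of $A+xB$ on this block together with $\eta$ and $\xi$ is $x\,\eta^{\tr}B\xi$ plus higher powers of $x$.
\end{proof}

\paragraph*{Extension fields.}
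If $W$ is a subspace and $\LL$ is a larger field, then $W_\LL$ is the span of $W$ over $\LL$. Extending the field preserves dimensions, sums, intersections and solution spaces of linear systems. The next fact follows by clearing denominators and comparing coefficients.

\begin{observation}\label{obs:disjoint}
Let $x$ and $y$ be disjoint sets of variables. Elements of $\F(x)$ that are linearly independent over $\F$ remain so over $\F(y)$.
\end{observation}

\paragraph*{Polynomials.}
We use two standard results. The first describes the dual of a Reed--Solomon code.

\begin{lemma}[\cite{MS77}]\label{lem:rs}
Let $\alpha_1,\dots,\alpha_N$ be distinct field elements, let $w_j=\prod_{i\ne j}(\alpha_j-\alpha_i)^{-1}$, and let $0\le q\le N$. Then $\sum_j w_jy_jf(\alpha_j)=0$ for all polynomials $f$ of degree less than $q$ if and only if some polynomial $h$ of degree less than $N-q$ has $h(\alpha_j)=y_j$ for all $j$.
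\end{lemma}

The second is the existence of row-reduced bases. The version below follows from the usual one by multiplying each coordinate by a suitable power of $z$.

\begin{lemma}[\cite{For75,Kai80}]\label{lem:basis}
Let $\M\subseteq\LL[z]^n$ be an $\LL[z]$-submodule of rank $n$, and let $c_1,\dots,c_n$ be integers. Let $\M_d$ consist of the $v\in\M$ with $\deg v_h<c_h+d$ for all $h$. There are a basis $v^1,\dots,v^n$ of $\M$ and integers $\lambda_1,\dots,\lambda_n$ such that, for every integer $d$, the vectors $z^tv^i$ with $0\le t<\lambda_i+d$ form an $\LL$-basis of $\M_d$.
\end{lemma}

\section{High-Level Overview}

The algorithm maintains a growing set $H$ of stored lines and finally outputs a largest matching of $H$. It is built in three steps.
\begin{enumerate}
\item We reduce the problem to an \emph{improvement oracle}, which in one pass either raises a potential of $H$ or shows that $\nu(H)$ is close to $\nu$.
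\item We obtain the oracle by running the greedy algorithm on each level of a \emph{rank hierarchy}.
\item We carry out each greedy step by a rank computation in small space.
\end{enumerate}
The second step is the main one. This section explains it informally, and the proofs do not depend on it.

\paragraph*{Loads in bipartite graphs.}
Suppose $H$ is a graph between clients and servers. At level $s$, give every client $c-s$ tokens and every server room for $c+s$, and place as many tokens as possible. The load of a region of $H$ is, roughly, the level at which its tokens begin to fit. An edge from a client of load above $s$ to a server of load below $s$ lets us place another token at once. A longer search is needed only at vertices whose load is very close to $s$. If there are $k$ levels, a typical level has only $O(\nu/k)$ such vertices.

So at a typical level, a greedy pass places $\Omega(\nu-\nu(H))-O(\nu/k)$ further tokens. Take $k\approx1/\eps$ and $c\approx k^2$. When $\nu-\nu(H)\approx\eps\nu$, a level has about $c\eps\nu$ tokens left to gain, and gains about $\eps\nu$ in each pass. This suggests $O(c)=O(\eps^{-2})$ passes.

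\paragraph*{Capacities without vertices.}
Let $T$ be the matrix of Theorem~\ref{thm:lovasz}. To give each direction of $V$ a capacity, we replace the arguments of the form $\eta^{\tr}T\xi$ by vectors of polynomials, with $c-s$ coefficients for $\xi$ and $c+s$ for $\eta$. We evaluate them at $N$ points, use an independent copy of $T$ at each point, and add the results.

\paragraph*{Approaches that fail.}
Keeping a line only when it increases $\nu(H)$ stalls at ratio $1/2$, as a path with three edges shows. Taking $N$ much larger than $c$ also fails, because the rank then approaches the fractional optimum, in which a triangle is worth $3/2$. We take $N$ only slightly larger than $c$. The rank then lies between $2(c-s)\nu(H)$ and $2N\nu(H)$, so it tracks the integral optimum.

\paragraph*{Our algorithm.}
At each level we offer each arriving line to each of the $N$ copies, and accept it whenever the rank increases. At the end, every line of the stream vanishes as a form on a large part of the original left and right kernels. We evaluate these kernels at a copy that accepted few lines, and group the vectors of $V$ according to which are parallel as functionals on the result. The groups play the role of blossoms. The main point is that the ratios within a blossom depend only on the variables of its own lines. This forces different blossoms to be almost independent, and yields an upper bound on $\nu$.

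\section{Linear Matroid Parity in the Streaming Model}

\subsection{The Improvement Oracle Problem}

For an integer $k\ge1$, put $N=2(k+1)^2$. A function $\Phi_k$ is a \emph{$k$-potential} if every $H\subseteq E$ satisfies
\begin{equation}\label{eq:potential}
(1-1/k)\cdot 2Nk\,\nu(H)\le\Phi_k(H)\le 2Nk\,\nu(H).
\end{equation}
Figure~\ref{fig:problem} states what we need from one pass.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{.9\textwidth}
Given a stored set $H\subseteq E$ and one pass over $E$, find $X\subseteq E$ and an integer $g\ge|X|$ such that
\begin{equation}\label{eq:gain}
\Phi_k(H\cup X)\ge\Phi_k(H)+g \tag{GAIN}
\end{equation}
and
\begin{equation}\label{eq:gap}
\nu\le(1+8/k)\,\nu(H)+6g/k. \tag{GAP}
\end{equation}
Apart from the arriving line, only lines of $H\cup X$ may be stored.
\end{minipage}}
\caption{The improvement oracle problem for $\Phi_k$.}\label{fig:problem}
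\end{figure}

\begin{lemma}\label{lem:reduction}
Suppose that for every $k$, some $k$-potential has an improvement oracle. Then a matching of size at least $(1-\eps)\nu$ can be found in $O(\eps^{-2})$ passes while storing $O(\nu/\eps^2)$ lines.
\end{lemma}
\begin{proof}
In one pass, let $H$ be a greedy maximal matching. Every line contains a nonzero vector in the span of $H$, so $\nu\le2\nu(H)$. Now run phases $k=1,2,4,\dots$, ending with the first $k\ge14/\eps$. In phase $k$, call the oracle repeatedly. If $g\le\nu(H)$, end the phase. Otherwise add $X$ to $H$.

By \eqref{eq:gap}, phase $k$ ends with $\nu\le(1+14/k)\nu(H)$. A largest matching of the final $H$ is therefore a $(1-\eps)$-approximation.

It also follows that phase $k$ starts with $\nu(H)\ge(1-28/k)\nu$, which is trivial for $k=1$. By \eqref{eq:potential}, $\Phi_k$ can then grow by at most $2Nk\cdot29\nu/k=58N\nu$. By \eqref{eq:gain}, this bounds the sum of $g$ over all calls of the phase. Every call but the last has $g>\nu/2$. So the phase makes at most $116N+1$ passes and stores at most $58N\nu$ new lines. Summing over the phases proves the lemma.
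\end{proof}

\subsection{Rank Hierarchies}

Fix $k$ and put $c=N-k-1$. A \emph{level} is an integer $s$ with $0\le s\le k+1$. Every level satisfies
\begin{equation}\label{eq:params}
\frac{N}{1+1/k}\le c-s\le c+s\le N.
\end{equation}

\begin{definition}[Rank hierarchy]
Let $H_1,\dots,H_N\subseteq E$. For each \emph{copy} $j\in\{1,\dots,N\}$, take variables $\alpha_j$ and $x_{\ell,j}$ for $\ell\in H_j$. Let $\LL$ be the field of rational functions over $\F$ in all these variables, and let $T_j=\sum_{\ell\in H_j}x_{\ell,j}B_\ell$. Define $R_s(H_1,\dots,H_N)$ to be the rank of the $\LL$-bilinear form
\begin{equation}\label{eq:form}
(\eta,\xi)\mapsto\sum_{j=1}^N w_j\,\eta(\alpha_j)^{\tr}\,T_j\,\xi(\alpha_j)
\end{equation}
on $\eta,\xi\in\LL[z]^r$ with $\deg\eta<c+s$ and $\deg\xi<c-s$. Here $w_j$ is as in Lemma~\ref{lem:rs}. We write $R_s(H)$ when every $H_j$ equals $H$, and set
\[
\Phi_k(H)=\sum_{s=2}^{k+1}R_s(H).
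\]
\end{definition}

Setting some $x_{\ell,j}$ to zero cannot increase a rank, so $R_s$ is monotone in each argument.

\begin{lemma}\label{lem:sandwich}
We have $2(c-s)\nu(H)\le R_s(H)\le2N\nu(H)$. Hence $\Phi_k$ is a $k$-potential.
\end{lemma}
\begin{proof}
Each term of \eqref{eq:form} has rank at most $2\nu(H)$ by Theorem~\ref{thm:lovasz}. For the lower bound, keep only the first $c-s$ terms. Evaluation at $\alpha_1,\dots,\alpha_{c-s}$ maps both spaces of polynomials onto $(\LL^r)^{c-s}$, so the ranks of these terms add. Now \eqref{eq:potential} follows from \eqref{eq:params}.
\end{proof}

From now on we fix $H$, and $\LL$ and $T_j$ refer to the case $H_1=\dots=H_N=H$. The kernels of all levels form one nested family. Let
\begin{align*}
\M&=\{(\xi,\zeta)\in\LL[z]^r\times\LL[z]^r: T_j\xi(\alpha_j)=\zeta(\alpha_j)\text{ for all }j\},\\
\M_d&=\{(\xi,\zeta)\in\M:\deg\xi<c+d,\ \deg\zeta<N-c+d\}.
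\end{align*}
Then $\M_d\subseteq\M_{d+1}$, and multiplication by a linear polynomial also maps $\M_d$ into $\M_{d+1}$.

\begin{lemma}\label{lem:kernels}
At level $s$, taking first components identifies $\M_{-s}$ with the kernel of \eqref{eq:form} in $\xi$, and $\M_s$ with its kernel in $\eta$. In particular,
\[
R_s(H)=r(c-s)-\dim\M_{-s}=r(c+s)-\dim\M_s.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:rs} to each coordinate of $T_j\xi(\alpha_j)$ with $q=c+s$, and to each coordinate of $T_j\eta(\alpha_j)=-T_j^{\tr}\eta(\alpha_j)$ with $q=c-s$. The second component has degree less than $N$, so the first determines it.
\end{proof}

\begin{observation}\label{obs:swap}
Let $\pi$ be the automorphism of $\LL$ that exchanges the variables of two copies. Applied to coefficients, $\pi$ maps $\M_d$ onto itself, and $(\pi\xi)(\pi\alpha_j)=\pi(\xi(\alpha_j))$.
\end{observation}

\subsection{Rank Hierarchies and Loads}

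The module $\M$ contains every multiple of $\prod_j(z-\alpha_j)$, so it has rank $2r$. Lemma~\ref{lem:basis} provides a basis $(\xi_i,\zeta_i)$ and integers $\lambda_i$, which we call the \emph{loads}. They satisfy
\begin{equation}\label{eq:loads}
\deg\xi_i\le c-\lambda_i,\qquad \deg\zeta_i\le N-c-\lambda_i,\qquad \dim\M_{-s}=\sum_i(\lambda_i-s)^+.
\end{equation}
Thus the rank missing at level $s$ is the total load in excess of $s$. Summing over $s$, we see that raising $\Phi_k$ means lowering a truncated sum of squares of the loads.

Let $\Lambda_d$ be the span of $\M_d$ over the field $\LL(z)$. The $(\xi_i,\zeta_i)$ with $\lambda_i+d>0$ form a basis of it, so
\begin{equation}\label{eq:diff}
\dim\Lambda_d=\dim\M_d-\dim\M_{d-1}.
\end{equation}

\begin{definition}
For a level $s$, let
\[
\omega_s=\dim_{\LL(z)}\{\zeta:(0,\zeta)\in\Lambda_{-s}\},\qquad
\kappa_s=\dim_\LL\{\xi(\alpha_j):(\xi,\zeta)\in\M_{-s}\}.
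\]
\end{definition}

By Observation~\ref{obs:swap}, $\kappa_s$ does not depend on $j$. One may think of $\omega_s$ as the number of overloaded servers at level $s$. We first bound it together with $r-\kappa_s$.

\begin{lemma}\label{lem:degree}
Every level $s$ satisfies $\omega_s+r-\kappa_s\le2(1+1/k)\,\nu(H)$.
\end{lemma}
\begin{proof}
Consider the matrix whose rows are the $(\xi_i,\zeta_i)$ with $\lambda_i>s$. Let $\rho$ be the rank of its first $r$ columns over $\LL(z)$. The rows are independent, and there are $\rho+\omega_s$ of them. So there is a nonzero maximal minor $D(z)$ that uses $\rho$ of the first $r$ columns and $\omega_s$ of the last $r$. (If there are no rows, take $D=1$.) By \eqref{eq:loads},
\[
\deg D\le c\rho+(N-c)\omega_s-\sum_{\lambda_i>s}\lambda_i=(c-s)\rho+(N-c-s)\omega_s-\dim\M_{-s}.
\]

At $z=\alpha_j$ the rows become $(\xi_i(\alpha_j),T_j\xi_i(\alpha_j))$. Both the matrix and its first $r$ columns then have rank $\kappa_s$. Hence $\rho\ge\kappa_s$, and $(z-\alpha_j)^{\rho+\omega_s-\kappa_s}$ divides $D$. This holds for all $j$, so $\deg D\ge N(\rho+\omega_s-\kappa_s)$. Combining the two bounds with Lemma~\ref{lem:kernels} gives
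\begin{align*}
R_s(H)&\ge(c-s)r+(N-c+s)\rho-N\kappa_s+(c+s)\omega_s\\
&\ge(c-s)(r-\kappa_s+\omega_s).
\end{align*}
The claim follows from Lemma~\ref{lem:sandwich} and \eqref{eq:params}.
\end{proof}

The same numbers $\omega_s$ describe the kernels on the other side.

\begin{lemma}\label{lem:dual}
For $1\le s\le k+1$, the first components of the elements of $\M_s$ span a space of dimension $r-\omega_{s-1}$ over $\LL(z)$.
\end{lemma}
\begin{proof}
Let $(\xi,\zeta)\in\M_{1-s}$ and $(\eta,\theta)\in\M_s$. The polynomial $\xi\cdot\theta+\eta\cdot\zeta$ has degree less than $N$. It vanishes at every $\alpha_j$ because $T_j$ is skew-symmetric, so it is zero. Thus $\Lambda_{1-s}$ and $\Lambda_s$ are orthogonal under this nondegenerate form on $\LL(z)^{2r}$.

Lemma~\ref{lem:kernels} gives $\dim\M_t=\dim\M_{-t}+2tr$ for $t\in\{s-1,s\}$. By \eqref{eq:diff}, $\dim\Lambda_s=2r-\dim\Lambda_{1-s}$, so each space is the orthogonal complement of the other. A vector $\zeta$ is therefore orthogonal to all first components of $\Lambda_s$ exactly when $(0,\zeta)\in\Lambda_{1-s}$.
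\end{proof}

\subsection{An Improvement Oracle from a Rank Hierarchy}

The oracle runs a separate greedy algorithm at every level, all in the same pass. It is given in Figure~\ref{fig:oracle}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{.9\textwidth}
\begin{enumerate}
\item Set $X_{s,j}\gets\emptyset$ for $2\le s\le k+1$ and $1\le j\le N$.
\item When a line $\ell$ arrives, go through all pairs $(s,j)$. Add $\ell$ to $X_{s,j}$ if doing so increases $R_s(H\cup X_{s,1},\dots,H\cup X_{s,N})$.
\item Let $g_s=\sum_j|X_{s,j}|$. Return $X=\bigcup_{s,j}X_{s,j}$ and $g=\sum_s g_s$.
\end{enumerate}
\end{minipage}}
\caption{The greedy oracle.}\label{fig:oracle}
\end{figure}

\paragraph*{Correctness of the oracle.}
Each addition raises a rank. By monotonicity $R_s(H\cup X)\ge R_s(H)+g_s$, which proves \eqref{eq:gain}. The rest of this subsection proves \eqref{eq:gap}.

Fix a level $s\ge2$. Let $Y_j\subseteq V$ be the span of the lines in $X_{s,j}$ at the end of the pass. Renumber the copies so that $|X_{s,1}|\le g_s/N$. Define
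\[
\M^\circ_d=\{(\xi,\zeta)\in\M_d:\xi(\alpha_j)\perp Y_j\text{ for all }j\}.
\]
This space has codimension at most $2g_s$ in $\M_d$. The next lemma is the only further property of the pass that we use.

\begin{lemma}\label{lem:neutral}
If $(\xi,\zeta)\in\M^\circ_{-s}$ and $(\eta,\theta)\in\M^\circ_s$, then $\eta(\alpha_j)^{\tr}B_\ell\,\xi(\alpha_j)=0$ for all $\ell\in E$ and all $j$.
\end{lemma}
\begin{proof}
If $\ell\in X_{s,j}$, then $B_\ell\xi(\alpha_j)=B_\ell\eta(\alpha_j)=0$. This settles that case. With Lemma~\ref{lem:kernels}, it also shows that $\xi$ and $\eta$ lie in the kernels of the level-$s$ form throughout the pass.

If $\ell\notin X_{s,j}$, then when $\ell$ was offered, adding $xB_\ell$ to copy $j$ with a new variable $x$ would not have raised the rank. This includes $\ell\in H$, where the addition only replaces $x_{\ell,j}$ by $x_{\ell,j}+x$. Now apply Observation~\ref{obs:first}.
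\end{proof}

We evaluate the two kernels at the first copy, and record which vectors over the \emph{original} field are orthogonal to them:
\begin{align*}
K&=\{\xi(\alpha_1):(\xi,\zeta)\in\M^\circ_{-s}\},& U&=\{a\in V:a\perp K\},\\
C&=\{\eta(\alpha_1):(\eta,\theta)\in\M^\circ_{s}\},& S&=\{a\in V:a\perp C\}.
\end{align*}
Then $K\subseteq C$ and $S\subseteq U$, and
\begin{equation}\label{eq:K}
\dim K\ge\kappa_s-2g_s.
\end{equation}

\begin{lemma}\label{lem:S}
$\dim S\le\omega_{s-2}+4g_s$.
\end{lemma}
\begin{proof}
Let $\M'$ consist of the $(\eta,\theta)\in\M^\circ_{s-1}$ for which all coefficients of $\eta$ are orthogonal to $Y_1$. Its codimension in $\M_{s-1}$ is at most $2g_s+N\dim Y_1\le4g_s$. We claim that $a\cdot\eta$ is the zero polynomial whenever $a\in S$ and $(\eta,\theta)\in\M'$.

It vanishes at $\alpha_1$ by the definition of $S$. For $j\ne1$, let $\pi$ exchange copies $1$ and $j$, and put $(\tilde\eta,\tilde\theta)=(z-\alpha_1)(\eta,\theta)$. By Observation~\ref{obs:swap}, $\pi(\tilde\eta,\tilde\theta)\in\M_s$. Since $\pi$ fixes $V$,
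\[
(\pi\tilde\eta)(\alpha_1)=\pi(\tilde\eta(\alpha_j))\perp Y_1,\qquad
(\pi\tilde\eta)(\alpha_j)=0,\qquad
(\pi\tilde\eta)(\alpha_i)=\pi(\tilde\eta(\alpha_i))\perp Y_i
\]
for all $i\notin\{1,j\}$. So $\pi(\tilde\eta,\tilde\theta)\in\M^\circ_s$, and $a$ is orthogonal to $\pi(\tilde\eta(\alpha_j))$. Hence $a\cdot\eta(\alpha_j)=0$. The polynomial $a\cdot\eta$ has $N$ roots and degree less than $N$, which proves the claim.

The first components of $\M_{s-1}$ therefore span a space of dimension at most $r-\dim S+4g_s$ over $\LL(z)$. By Lemma~\ref{lem:dual}, this dimension is $r-\omega_{s-2}$.
\end{proof}

\paragraph*{Blossoms.}
Each $a\in V\setminus S$ defines a nonzero linear functional $\eta\mapsto a\cdot\eta$ on $C$. Call two such vectors \emph{parallel} if their functionals are proportional over $\LL$. A parallel class together with $S$ is a subspace of $V$.

\begin{definition}
A \emph{blossom} is a subspace $W$ of this form that contains some line $\ell\in E$ with $\ell\not\subseteq U$. Let $\W$ be the set of blossoms. For $W\in\W$, let $d_W=\dim W-\dim S$, let $H_W=\{\ell\in H:\ell\subseteq W,\ \ell\not\subseteq U\}$, and let $x_W=\{x_{\ell,1}:\ell\in H_W\}$.
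\end{definition}

\begin{observation}\label{obs:cover}
Every line $\ell\in E$ with $\ell\not\subseteq U$ lies in exactly one blossom.
\end{observation}
\begin{proof}
Write $\ell=\langle b,b'\rangle$. By Lemma~\ref{lem:neutral}, $(b\cdot\eta)(b'\cdot\xi)=(b'\cdot\eta)(b\cdot\xi)$ for all $\xi\in K$ and $\eta\in C$. Some $\xi\in K$ is not orthogonal to $\ell$, so $b$ and $b'$ are linearly dependent as functionals on $C$. Hence $\ell$ lies in a blossom. Distinct blossoms meet only in $S$, so this blossom is unique.
\end{proof}

For each blossom fix $a_W\in W\setminus S$. There is an $\F$-linear map $f_W:W\to\LL$ with kernel $S$ such that
\begin{equation}\label{eq:ratio}
a\cdot\eta=f_W(a)\,(a_W\cdot\eta)\qquad\text{for all }a\in W,\ \eta\in C.
\end{equation}
Since $W\not\subseteq U$ and $K\subseteq C$, the vector $a_W$ is not orthogonal to $K$. Extend $f_W$ linearly to $W_\LL$, and let $W^0$ be the kernel of the extension. Then $W^0$ contains $S_\LL$, has dimension $\dim W-1$, and is orthogonal to $C$.

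\begin{lemma}\label{lem:local}
For every blossom $W$ and every $a\in W$, we have $f_W(a)\in\F(x_W)$.
\end{lemma}
\begin{proof}
Let $y$ be a new variable, and let $\tau:\LL\to\LL(y)$ be a field embedding that fixes $\F$. Let $C^\tau$ be the span of $\tau(C)$ over $\LL(y)$. Applying $\tau$ to \eqref{eq:ratio} gives $a\cdot\eta=\tau(f_W(a))\,(a_W\cdot\eta)$ on $C^\tau$. So if $C$ and $C^\tau$ share a vector that is not orthogonal to $a_W$, then $\tau$ fixes $f_W(a)$.

The space $\M^\circ_s$ is defined by a linear system. Applying $\tau$ to its coefficients gives the \emph{$\tau$-system}, and $C^\tau$ consists of the values $\eta(\tau\alpha_1)$ over its solutions $(\eta,\theta)$. We find a shared vector for three kinds of $\tau$.

\emph{Case 1: $\tau$ replaces one variable of a copy $j\ne1$ by $y$.} Take $(\xi,\zeta)\in\M^\circ_{-s}$ with $a_W\cdot\xi(\alpha_1)\ne0$. The pair $(z-\tau\alpha_j)(\xi,\zeta)$ solves the $\tau$-system, since it vanishes at the only point where the conditions changed. So $\xi(\alpha_1)$ is a shared vector.

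\emph{Case 2: $\tau$ replaces $x_{\ell,1}$ by $y$, where $\ell\in H\setminus H_W$.} Some vector of $C$ is orthogonal to $\ell$ but not to $a_W$. If $\ell\subseteq U$, we can take it from $K$. Otherwise $\ell$ lies in another blossom $W'$, and we use that $a_W$ and $a_{W'}$ are not parallel. This vector is in the kernel of $B_\ell$, so the element of $\M^\circ_s$ that produces it also solves the $\tau$-system.

\emph{Case 3: $\tau$ adds $y$ to every $\alpha_j$.} If $(\eta,\theta)\in\M^\circ_s$, then $(\eta(z-y),\theta(z-y))$ solves the $\tau$-system. So $C\subseteq C^\tau$.

By the first two cases, $f_W(a)$ involves only $\alpha_1$ and $x_W$. By the third, it does not involve $\alpha_1$.
\end{proof}

The sets $x_W$ are pairwise disjoint. This gives the two properties of blossoms that we need.

\begin{lemma}\label{lem:independent}
$\dim U+\sum_{W\in\W}(d_W-1)\le r-\dim K$.
\end{lemma}
\begin{proof}
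The spaces $U_\LL$ and $W^0$ are all orthogonal to $K$. It suffices to show that they are independent modulo $S_\LL$. Fix $W$ and put $Q=U_\LL+\sum_{W'\ne W}(W')^0$. We show that $Q\cap W_\LL=S_\LL$.

Let $\LL_0$ be the subfield of $\LL$ generated over $\F$ by the variables outside $x_W$. By Lemma~\ref{lem:local}, $Q$ is spanned by vectors with entries in $\LL_0$, and hence so is $Q\cap W_\LL$. Let $a$ be such a vector in the intersection. Since $a\perp K$, equation \eqref{eq:ratio} gives $f_W(a)=0$. The values of $f_W$ on a basis of $W/S$ lie in $\F(x_W)$ and are linearly independent over $\F$. By Observation~\ref{obs:disjoint} they are independent over $\LL_0$, so $a\in S_\LL$.
\end{proof}

Let $P$ be a matrix over $\F$ for the quotient map $V\to V/S$. Put $T_W=\sum_{\ell\in H_W}x_{\ell,1}B_\ell$ and $t_W=\rank(PT_WP^{\tr})$.

\begin{lemma}\label{lem:singular}
Every blossom satisfies $t_W\le d_W-1$.
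\end{lemma}
\begin{proof}
Take $(\xi,\zeta)\in\M^\circ_{-s}$ with $a_W\cdot\xi(\alpha_1)\ne0$. For each blossom $W'$, put $v_{W'}=T_{W'}\xi(\alpha_1)\in W'_\LL$. By Lemma~\ref{lem:neutral}, $v_{W'}\perp C$, so $f_{W'}(v_{W'})=0$. Lines inside $U$ are orthogonal to $\xi(\alpha_1)$, and therefore
\begin{equation}\label{eq:sum}
\zeta(\alpha_1)=T_1\xi(\alpha_1)=\sum_{W'\in\W}v_{W'}.
\end{equation}
We will show that $v_W\in S_\LL$.

Let $\tau$ replace the variables $x_W$ by new variables, and put $(\xi',\zeta')=\tau(\xi,\zeta)$. This pair satisfies the conditions of all copies $j\ne1$. So $(z-\alpha_1)(\xi',\zeta')$ lies in the span of $\M^\circ_s$ over the larger field. For $j\ne1$, Lemma~\ref{lem:neutral} now gives
\[
\xi'(\alpha_j)\cdot\zeta(\alpha_j)=\xi'(\alpha_j)^{\tr}T_j\,\xi(\alpha_j)=0.
\]
The polynomial $\xi'\cdot\zeta$ has degree less than $N-1$, so it is zero. In particular, it vanishes at $\alpha_1$.

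Write $f^\tau_{W'}$ for the linear extension of the map $a\mapsto\tau(f_{W'}(a))$ on $W'$. Applying $\tau$ to \eqref{eq:ratio} and using \eqref{eq:sum},
\[
0=\xi'(\alpha_1)\cdot\zeta(\alpha_1)=\sum_{W'\in\W}f^\tau_{W'}(v_{W'})\,\bigl(a_{W'}\cdot\xi'(\alpha_1)\bigr).
\]
For $W'\ne W$ we have $f^\tau_{W'}=f_{W'}$ by Lemma~\ref{lem:local}, so those terms vanish. Since $a_W\cdot\xi'(\alpha_1)\ne0$, we get $f^\tau_W(v_W)=0$. The values of $f^\tau_W$ on a basis of $W/S$ involve only the new variables, so they are independent over $\LL$ by Observation~\ref{obs:disjoint}. Hence $v_W\in S_\LL$.

As $\xi(\alpha_1)\perp S$, we can write $\xi(\alpha_1)=P^{\tr}\bar\xi$. Then $PT_WP^{\tr}\bar\xi=Pv_W=0$. The columns of the alternating matrix $PT_WP^{\tr}$ thus lie in $PW_\LL$ and are orthogonal to $\bar\xi$. The vector $Pa_W$ is not orthogonal to $\bar\xi$, so they span a proper subspace of $PW_\LL$.
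\end{proof}

We can now compare the optimum of the whole stream with that of the stored lines.

\begin{lemma}\label{lem:certificate}
$\nu+\nu(H)\le\dim S+r-\dim K$.
\end{lemma}
\begin{proof}
Replacing a matrix $T$ by $PTP^{\tr}$ lowers its rank by at most $2\dim S$. Apply this to the matrices of Theorem~\ref{thm:lovasz} for $E$ and for $H$, and group the lines as in Observation~\ref{obs:cover}. The lines inside $U$ contribute rank at most $\dim U-\dim S$. Those of a blossom $W$ contribute an alternating matrix whose columns lie in a space of dimension $d_W$. Hence
\[
2\nu\le\dim S+\dim U+\sum_W2\lfloor d_W/2\rfloor,\qquad
2\nu(H)\le\dim S+\dim U+\sum_W t_W.
\]
The rank $t_W$ is even. By Lemma~\ref{lem:singular}, it is at most $d_W-1$ for odd $d_W$ and at most $d_W-2$ for even $d_W$. In both cases $2\lfloor d_W/2\rfloor+t_W\le2(d_W-1)$. Add the two displayed inequalities and apply Lemma~\ref{lem:independent}.
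\end{proof}

\begin{lemma}\label{lem:oracle}
The algorithm of Figure~\ref{fig:oracle} is an improvement oracle for $\Phi_k$.
\end{lemma}
\begin{proof}
Only \eqref{eq:gap} remains. For each level $s\ge2$, Lemmas~\ref{lem:certificate} and~\ref{lem:S}, inequality \eqref{eq:K} and Lemma~\ref{lem:degree} give
\begin{align*}
\nu+\nu(H)&\le\omega_{s-2}+r-\kappa_s+6g_s\\
&\le2(1+1/k)\,\nu(H)+(\omega_{s-2}-\omega_s)+6g_s.
\end{align*}
Now average over $s=2,\dots,k+1$. The differences $\omega_{s-2}-\omega_s$ sum to at most $\omega_0+\omega_1\le2\omega_0$. The proof of Lemma~\ref{lem:degree} shows that $\omega_0\le R_0(H)/c\le2N\nu(H)/c$, and $N/c\le4/3$, so $\omega_0\le3\nu(H)$. Therefore
\[
\nu\le(1+2/k)\,\nu(H)+6\nu(H)/k+6g/k.\qedhere
\]
\end{proof}

\subsection{Rank Hierarchies in the Semi-Streaming Model}

The kernels, loads and blossoms occur only in the analysis. The algorithm itself needs nothing but ranks, and we now compute them in small space. Let $\F$ be finite, and suppose that each input vector has at most $\sigma$ nonzero entries. A word has $O(\log(|\F|mr/\eps))$ bits.

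We use the black-box rank algorithm of Kaltofen and Saunders~\cite{KS91}. For a $D\times D$ matrix over a finite field $\F'$, it uses $O(D)$ matrix--vector products, $\mathrm{poly}(D)$ further field operations and storage for $O(D)$ field elements. It errs with probability $O(D^2/|\F'|)$.

\begin{lemma}\label{lem:space}
Let $k=O(1/\eps)$, and suppose that $H_1\cup\dots\cup H_N$ consists of $h$ stored lines. Then $R_s(H_1,\dots,H_N)$ can be computed deterministically in $O(\sigma hN)$ words. It can also be computed in the same space and in polynomial time, with error probability $(\eps/(2mr))^{\gamma}$ for any fixed $\gamma$.
\end{lemma}
\begin{proof}
Discard the coordinates of $V$ that no stored line uses. Rescaling the variables $x_{\ell,j}$ removes the factors $w_j$ without changing the rank. In the monomial bases, and after padding with zeros, \eqref{eq:form} is then a square matrix of order $D\le2\sigma hN$. Its entries are polynomials of degree at most $2N$ in at most $(h+1)N$ variables, so its minors have degree at most $2ND$.

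Take an extension $\F'$ of $\F$ that has at least $(2mr/\eps)^{\gamma'}$ elements, for a large constant $\gamma'$, and whose elements fit in $O(1)$ words. Assigning values in $\F'$ to the variables never increases the rank. By the Schwartz--Zippel lemma, a random assignment preserves it with probability at least $1-2ND/|\F'|$. Given an assignment, we can multiply the matrix by a vector using $O(\sigma hN)$ words: evaluate $\xi$ at each $\alpha_j$, apply $T_j$ one line at a time, and accumulate the results. The randomized claim now follows from~\cite{KS91}.

For the deterministic claim, try all assignments and take the largest rank. For each assignment, choose a maximal independent set of columns greedily, testing independence by trying all coefficient vectors. The counters take $O(\sigma hN)$ words.
\end{proof}

Putting the pieces together gives the result stated in the introduction.

\begin{theorem}\label{thm:main}
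For every field $\F$ and every $\eps\in(0,1)$, a deterministic streaming algorithm finds a matching of at least $(1-\eps)\nu$ lines in $O(\eps^{-2})$ passes while storing $O(\nu/\eps^2)$ lines.

If $\F$ is finite and the input vectors have at most $\sigma$ nonzero entries each, its total memory is $O(\sigma\nu/\eps^4)$ words. In this case a randomized version meets the same bounds in time $\mathrm{poly}(m,r,1/\eps,\log|\F|)$, with high probability.
\end{theorem}
\begin{proof}
The first statement follows from Lemmas~\ref{lem:reduction}, \ref{lem:sandwich} and~\ref{lem:oracle}.

For the second, the sets $X_{s,j}$ have total size $g=O(\nu/\eps^2)$, and each test made by the oracle is covered by Lemma~\ref{lem:space} with $h=O(\nu/\eps^2)$ and $N=O(\eps^{-2})$. By Theorem~\ref{thm:lovasz}, the same method computes $\nu(H)$ for a stored set $H$. This suffices for the initial greedy pass and for the stopping rule in Lemma~\ref{lem:reduction}. To produce the output, go through the stored lines and delete each one whose removal preserves $\nu(H)$. What remains is a largest matching of $H$.

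There are $\mathrm{poly}(m,1/\eps)$ rank computations in all. For large enough $\gamma$, a union bound shows that the randomized version performs all of them correctly with high probability.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Ass24} S.~Assadi. A simple $(1-\eps)$-approximation semi-streaming algorithm for maximum (weighted) matching. \emph{SOSA}, 2024.

\bibitem{ABL23} S.~Assadi, A.~Bernstein, and Z.~Langley. All-norm load balancing in graph streams via the multiplicative weights update method. \emph{ITCS}, 2023.

\bibitem{ALT21} S.~Assadi, S.~C. Liu, and R.~E. Tarjan. An auction algorithm for bipartite matching in streaming and massively parallel computation models. \emph{SOSA}, 2021.

\bibitem{BT25} J.~Blikstad and T.-W. Tu. Efficient matroid intersection via a batch-update auction algorithm. \emph{SOSA}, 2025.

\bibitem{CGGRT26} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, and T.~Thierauf. Bipartite matching is in NC. Preprint, 2026.

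\bibitem{Che26} J.~Chen. Faster semi-streaming and dynamic approximate maximum weight matchings in general graphs: A unified framework. arXiv:2611.02105, 2026.

\bibitem{CLL14} H.~Y. Cheung, L.~C. Lau, and K.~M. Leung. Algebraic algorithms for linear matroid parity problems. \emph{ACM Trans. Algorithms}, 10(3), 2014.

\bibitem{DM17} H.~Derksen and V.~Makam. Polynomial degree bounds for matrix semi-invariants. \emph{Adv. Math.}, 310, 2017.

\bibitem{FKMSZ05} J.~Feigenbaum, S.~Kannan, A.~McGregor, S.~Suri, and J.~Zhang. On graph problems in a semi-streaming model. \emph{Theor. Comput. Sci.}, 348, 2005.

\bibitem{FMU22} M.~Fischer, S.~Mitrovi\'c, and J.~Uitto. Deterministic $(1+\eps)$-approximate maximum matching with $\mathrm{poly}(1/\eps)$ passes in the semi-streaming model and beyond. \emph{STOC}, 2022.

\bibitem{For75} G.~D. Forney. Minimal bases of rational vector spaces, with applications to multivariable linear systems. \emph{SIAM J. Control}, 13(3), 1975.

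\bibitem{GS86} H.~N. Gabow and M.~Stallmann. An augmenting path algorithm for linear matroid parity. \emph{Combinatorica}, 6, 1986.

\bibitem{Gee00} J.~F. Geelen. An algebraic matching algorithm. \emph{Combinatorica}, 20, 2000.

\bibitem{GI05} J.~F. Geelen and S.~Iwata. Matroid matching via mixed skew-symmetric matrices. \emph{Combinatorica}, 25, 2005.

\bibitem{GK16} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica}, 36, 2016.

\bibitem{HI26} K.~Hamada and S.~Iwata. A shortest augmenting path algorithm for linear matroid parity. arXiv:2610.03030, 2026.

\bibitem{HK26} C.-C. Huang and Y.~Kobayashi. Auction-based algorithms for matroid intersection: Near-linear query complexity and constant-pass semi-streaming. arXiv:2609.38685, 2026.

\bibitem{IQS17} G.~Ivanyos, Y.~Qiao, and K.~V. Subrahmanyam. Non-commutative Edmonds' problem and matrix semi-invariants. \emph{Comput. Complexity}, 26, 2017.

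\bibitem{JK82} P.~M. Jensen and B.~Korte. Complexity of matroid property algorithms. \emph{SIAM J. Comput.}, 11, 1982.

\bibitem{Kai80} T.~Kailath. \emph{Linear Systems}, Section 6.3. Prentice-Hall, 1980.

\bibitem{KS91} E.~Kaltofen and B.~D. Saunders. On Wiedemann's method of solving sparse linear systems. \emph{AAECC}, 1991.

\bibitem{LSV13} J.~Lee, M.~Sviridenko, and J.~Vondr\'ak. Matroid matching: The power of local search. \emph{SIAM J. Comput.}, 42, 2013.

\bibitem{LNNS26} Y.~P. Liu, K.~Naidu, H.-A. Nguyen, and J.~Sundaresan. An unconditional space-approximation lower bound for semi-streaming matching. arXiv:2610.36577, 2026.

\bibitem{Lov79} L.~Lov\'asz. On determinants, matchings, and random algorithms. \emph{FCT}, 1979.

\bibitem{Lov80} L.~Lov\'asz. Selecting independent lines from a family of lines in a space. \emph{Acta Sci. Math. (Szeged)}, 42, 1980; and The matroid matching problem, in \emph{Algebraic Methods in Graph Theory}, 1981.

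\bibitem{MS77} F.~J. MacWilliams and N.~J.~A. Sloane. \emph{The Theory of Error-Correcting Codes}, Chapter 10. North-Holland, 1977.

\bibitem{McG05} A.~McGregor. Finding graph matchings in data streams. \emph{APPROX}, 2005.

\bibitem{MMSS25} S.~Mitrovi\'c, A.~Mukherjee, P.~Sankowski, and W.-H. Sheu. Faster semi-streaming matchings via alternating trees. arXiv:2412.19057, 2024.

\bibitem{OS23} T.~Oki and T.~Soma. Algebraic algorithms for fractional linear matroid parity via non-commutative rank. \emph{SODA}, 2023.

\bibitem{Qua24} K.~Quanrud. Adaptive sparsification for matroid intersection. \emph{ICALP}, 2024.

\bibitem{Ter26a} T.~Terao. Improved pass complexity for semi-streaming matching in general graphs via budgeted price approach. arXiv:2610.22718, 2026.

\bibitem{Ter26b} T.~Terao. Faster graphic matroid parity: Breaking the $nm$ time complexity barrier. arXiv:2611.02287, 2026.

\end{thebibliography}

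\end{document}
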